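\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{{\mathbf 1}}
\newcommand{\loc}{{\mathrm{loc}}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Full $\Gamma$-convergence of the entropy cost]
{Full $\Gamma$-convergence of the entropy cost for scalar conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cost of steering the viscous approximation of a
one-dimensional scalar conservation law towards a prescribed weak
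solution. Bellettini, Bertini, Mariani and Novaga bounded the rescaled
cost from below, as the viscosity vanishes, by a weighted positive part
of the entropy production. They left open whether this bound is attained
outside a special class of solutions. We prove that it is attained at
every weak solution. The resulting $\Gamma$-convergence holds in both
the strong and the weak topology. It holds for every Lipschitz flux,
with no convexity or genuine nonlinearity assumption, and for continuous
diffusion and conductivity coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Consider the conservation law
\begin{equation}\label{e:cl}
u_t+f(u)_x=0,\qquad (t,x)\in(0,T)\times\R,
\end{equation}
for a density $u$ with values in $[0,1]$ and a Lipschitz flux $f$. The
Cauchy problem has in general many weak solutions. Exactly one of them,
the \emph{entropic} solution, dissipates all convex entropies, and it is
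the one selected by vanishing viscosity. To reach the others from the
viscous equation one has to apply an external field $E$, as in
\begin{equation}\label{e:control}
u_t+f(u)_x=\frac\eps2\big(D(u)u_x\big)_x-\big(\sigma(u)E\big)_x .
\end{equation}
Here $D$ is the diffusion coefficient and $\sigma$ the conductivity. A
non-entropic shock can be sustained by a field of order one acting on a
layer of width $\eps$. The natural \emph{cost} of a trajectory is therefore
\begin{equation}\label{e:cost}
H_\eps(u)=\inf_E\frac1{2\eps}\iint dt\,dx\,\sigma(u)E^2,
\end{equation}
where $E$ ranges over the fields for which \eqref{e:control} holds.

The interest in this functional comes from large deviations. Jensen and
Varadhan \cite{Je,Va} found that atypical evolutions of the totally
asymmetric simple exclusion process are weak solutions to \eqref{e:cl},
penalized by the positive part of their entropy production. The cost
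\eqref{e:cost} plays the same role for viscous conservation laws with
small noise \cite{Ma}. Its limit as $\eps\to0$ was studied by
Bellettini, Bertini, Mariani and Novaga \cite{BBMN}. Their candidate
limit is
\[
H(u)=\int dv\,\varrho_u^+(v;dt,dx)\,\frac{D(v)}{\sigma(v)},
\]
where $u$ is a weak solution and $\varrho_u(v)$ is the production of the
Kruzkov entropy $\frac12|u-v|$. They proved the $\Gamma$-liminf
inequality in the strong topology. They obtained the $\Gamma$-limsup
inequality for \emph{entropy-splittable} solutions, in which production
and dissipation of entropy are suitably separated. For this they assumed
that $f$ is $C^2$ and affine on no interval, that $D$ and $\sigma$ are
H\"older continuous with exponent larger than $1/2$, and that
$\sigma(u)$ is locally bounded away from zero. Upper bounds for related
functionals in a $BV$ setting are in \cite{Po}. The general case is
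harder because solutions with $H(u)<+\infty$ need not have bounded
variation. As far as we know it has remained open, even for the Burgers
flux.

Much has since been learned about such solutions. Their jump set is
rectifiable \cite{DOW}. Marconi \cite{Mar} proved that the entropy
production is concentrated on it when $f$ is uniformly convex. Ancona,
Marconi and Talamini \cite{AMT} extended the concentration property to
$C^2$ fluxes satisfying a non-degeneracy condition. These results do not
provide recovery sequences. On the probabilistic side, Quastel and Tsai
\cite{QT} used exact formulas to prove a full large deviations principle
for the exclusion process above. Their rate functional is the relaxation
of the Jensen--Varadhan functional from a class of elementary solutions.
Das, Dauvergne and Vir\'ag \cite{DDV} proved a large deviations principle
for the directed landscape, in which the metrics of finite rate are
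described by measures on countably many paths. In both works the flux is
quadratic.

In this paper we prove that $H_\eps$ $\Gamma$-converges to $H$ on the
whole space. We need none of the additional hypotheses listed above: $f$
is any Lipschitz function, $D$ and $\sigma$ are continuous, and $u$ may
take values where $\sigma$ vanishes. We also prove the $\Gamma$-liminf
inequality in the weak topology, in which $\{H_\eps\}$ is equicoercive
for every flux. As by-products, we show that $H(u)$ is always given by
the formula valid for $BV$ solutions, and we obtain the density
statement left open in \cite{BBMN}.

We do not regularize $u$. We apply a field only along finitely many
pieces of its shocks, and show that the solution to \eqref{e:control}
then follows $u$. The estimate is made in the uniform norm for the
potential $b$, defined by $b_x=u$ and $b_t=-f(u)$. In this norm only one
point has to be examined at each time, so the total length of the shocks
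plays no role. The information needed on $u$ comes from a counting
formula: $\varrho_u^+(v)$ is the rate at which the graph of $b$ acquires
new pairs of intersections with the affine solutions of slope $v$.

Several ingredients have earlier sources. Counting intersections is the
method of Sturm and Matano \cite{Mat}. That a small entropy production
makes $b$ almost a viscosity solution is, for the Burgers flux, an idea
of De Lellis, Otto and Westdickenberg \cite{DOW2}, quantified by Lamy and
Otto \cite{LO}. The field sustaining a single shock is the one suggested
by time reversal, as in \cite{BBMN}. Retaining finitely many curves has a
counterpart in \cite{DDV}, and our barriers are perturbed test functions
in the sense of Evans \cite{Ev}.

\section{Notation and results}

Throughout the paper $f$ is Lipschitz on $[0,1]$ with constant $\lambda$,
the functions $D$ and $\sigma$ are continuous on $[0,1]$, $D>0$ on
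$[0,1]$, and $\sigma>0$ on $(0,1)$. These are the standing assumptions of
\cite{BBMN}, and we make no others. We set $a:=D/\sigma$, so that
$\inf a>0$ and $1/a\in C([0,1])$. We write $\Omega:=(0,T)\times\R$, and
$\iint$ for the Lebesgue integral over $\Omega$. Gradient and divergence
are taken in $(t,x)$, and $|A|$ is the Lebesgue measure of $A$.

\medskip\noindent\textit{Scalar conservation law}

Let $U$ be the compact metrizable space of measurable functions
$\R\to[0,1]$ with the weak* topology. Let $\mc U:=C([0,T];U)$, with
uniform convergence. We denote by $\mc X$ the same set with a stronger
topology: $u^n\to u$ in $\mc X$ iff $u^n\to u$ both in $\mc U$ and in
$L_{1,\loc}([0,T]\times\R)$. A \emph{weak solution} is an element of
$\mc U$ satisfying \eqref{e:cl} in distributions on $\Omega$. It has a
Lipschitz \emph{potential} $b$ on $[0,T]\times\R$, unique up to a
constant, with $b_t=-f(u)$ a.e.\ and $b_x(t)=u(t)$ for every $t$.

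\medskip\noindent\textit{Parabolic cost functional}

The precise form of \eqref{e:cost} is as follows. If $u\in\mc U$ and
$u_x\in L_{2,\loc}([0,T]\times\R)$, then
\begin{equation}\label{e:Heps}
H_\eps(u):=\frac1\eps\sup_{\varphi\in C^\infty_{\rm c}(\Omega)}
\iint\Big[-u\varphi_t-f(u)\varphi_x+\frac\eps2D(u)u_x\varphi_x
-\frac12\sigma(u)\varphi_x^2\Big].
\end{equation}
Otherwise $H_\eps(u):=+\infty$.

\medskip\noindent\textit{Entropy production}

For $v,z\in[0,1]$ and a weak solution $u$, set
\[
Z^v(z):=\big(|z-v|,\ \sgn(z-v)[f(z)-f(v)]\big),\qquad
\varrho_u(v):=\tfrac12\dv Z^v(u).
\]
For a distribution $m$ on $\Omega$ let
$\|m^+\|:=\sup\{m(\varphi):\varphi\in C^\infty_{\rm c}(\Omega),\,
0\le\varphi\le1\}$. If this number is finite, then $m$ is a Radon measure
and $\|m^+\|$ is the mass of its positive part. We define
\begin{equation}\label{e:H}
H(u):=\int_0^1dv\,a(v)\,\|\varrho_u^+(v)\|
\end{equation}
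on weak solutions, and $H:=+\infty$ elsewhere. If $\eta\in C^2([0,1])$
and $q'=\eta'f'$, then
\begin{equation}\label{e:kruz}
(\eta,q)(z)=\frac12\int_0^1dv\,\eta''(v)Z^v(z)
\end{equation}
up to a constant vector and a multiple of $(z,f(z))$. Hence
$\eta(u)_t+q(u)_x=\int dv\,\eta''(v)\varrho_u(v)$, and by
\cite[Prop.~2.3]{BBMN} the functional \eqref{e:H} is the one introduced
there.

\medskip\noindent\textit{$\Gamma$-entropy cost of weak solutions}

Our main result is the following.

\begin{theorem}\label{t:main}
As $\eps\to0$, the functionals $H_\eps$ $\Gamma$-converge to $H$ both on
$\mc X$ and on $\mc U$. More precisely:
\begin{itemize}
\item[(i)] If $u^\eps\to u$ in $\mc U$, then
$\varliminf_\eps H_\eps(u^\eps)\ge H(u)$.
\item[(ii)] If $H(u)<+\infty$, there exist $u^\eps$ such that
$u^\eps(0)=u(0)$, $u^\eps\to u$ in $\mc X$, and $H_\eps(u^\eps)\to H(u)$.
\end{itemize}
\end{theorem}

The family $\{H_\eps\}$ is equicoercive on $\mc U$ by
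\cite[Lemma~3.3]{BBMN}. Therefore, for every $u_0\in U$ and every bounded
continuous $G:\mc U\to\R$,
\[
\lim_{\eps\to0}\ \inf_{u(0)=u_0}\big[H_\eps(u)+G(u)\big]
=\min_{u(0)=u_0}\big[H(u)+G(u)\big].
\]
If $f$ is affine on no interval, equicoercivity holds on $\mc X$
\cite[Theorem~2.5]{BBMN}, and it is enough that $G$ be bounded and
continuous on $\mc X$.

The proof also extends the formula of \cite[Remark~2.7]{BBMN} from $BV$
solutions to all solutions of finite cost. For smooth non-degenerate
fluxes the underlying concentration property is due to \cite{Mar,AMT}.

\begin{corollary}\label{c:shock}
Let $H(u)<+\infty$. There exist countably many Lipschitz curves
$\gamma_k$, Borel sets $A_k'\subset(0,T)$ over which their graphs are
pairwise disjoint, and one-sided Dini derivatives $u_k^\pm(t)$ of
$b(t,\cdot)$ at $\gamma_k(t)$, with the following properties. On $A_k'$
we have $f(u_k^+)-f(u_k^-)=\dot\gamma_k\,(u_k^+-u_k^-)$, and
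\[
H(u)=\sum_k\int_{A_k'}\!dt\int_{u_k^-\wedge u_k^+}^{u_k^-\vee u_k^+}
\!\!dv\,a(v)\Big[\sgn(u_k^+-u_k^-)
\big(f(u_k^-)+\dot\gamma_k\,(v-u_k^-)-f(v)\big)\Big]^+.
\]
\end{corollary}

We finally recall the class $\mc S_\sigma$ of
\cite[Definition~2.4]{BBMN}. It consists of the $u$ with $H(u)<+\infty$
and $\sigma(u)$ locally bounded away from zero, for which there exist
closed sets $E^\pm$ with two properties. First,
$\supp\varrho_u^\pm(v)\subset E^\pm$ for a.e.\ $v$. Second, bounded
subsets of $E^+\cap E^-$ have nowhere dense projection on the time axis.

\begin{corollary}\label{c:dense}
If $H(u)<+\infty$, there exist $\tilde u^n\in\mc S_\sigma$ such that
$\tilde u^n\to u$ in $\mc X$ and $H(\tilde u^n)\to H(u)$. Each
$\tilde u^n$ is entropic outside a compact subset of finitely many
Lipschitz graphs.
\end{corollary}

The compact sets in this statement project onto nowhere dense sets of
times, which in general have positive measure. In particular the
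$\tilde u^n$ need not be piecewise smooth. We do not prove that solutions
with finitely many shocks are dense in energy, and we make no claim about
large deviations for stochastic models.

\medskip\noindent\textit{Outline of the proofs}

In Section~\ref{s:3} we represent $\varrho_u^+(v)$ by counting the points
at which level sets of $b-vx+f(v)t$ are born. This yields rectifiability
and a lower semicontinuity property under weak convergence. In
Section~\ref{s:4} we describe $b$ near a Lipschitz curve.
Theorem~\ref{t:main} and its corollaries are proved in Section~\ref{s:5}.
The $\Gamma$-limsup result of \cite{BBMN} is not used.
Appendix~\ref{s:A} records the consequence for Hamilton--Jacobi
equations.

\section{Representation of $\varrho_u$ by level sets}\label{s:3}

Fix $\Lambda>\lambda$. For $p=(t,x)$ and $p'=(t',x')$ we write
$p\preceq p'$ iff $|x'-x|\le\Lambda(t'-t)$. A \emph{triangle} is a set
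$\Delta=\{p:p\preceq p_1\}\cap\{t\ge t_0\}$. Its apex is $p_1$, and its
base $\Delta_0$ is the side on $\{t=t_0\}$. A \emph{diamond} is a set
$Q=\{p:p_0\preceq p\preceq p_1\}$. We denote by $\partial^-Q$ the union
of its two sides through $p_0$, and by $\partial^+Q$ the union of the
other two. Triangles and diamonds have nonempty interior, and in this
section they are contained in $\Omega$. They are called \emph{rational}
if the data $t_0,p_0,p_1$ are rational.

Let $w$ be a Lipschitz function on $\Omega$ such that
\begin{equation}\label{e:time}
|w_t|\le\lambda|w_x|\quad\text{a.e.,}\qquad\text{and set}\quad
Z:=\big(|w_x|,\,-\sgn(w_x)w_t\big).
\end{equation}
The example we have in mind is
\begin{equation}\label{e:wv}
w^v:=b-P^v,\qquad P^v(t,x):=vx-f(v)t,
\end{equation}
where $b$ is the potential of a weak solution $u$. In this case
$Z=Z^v(u)$.

\begin{definition}
A bounded vector field $Y$ \emph{dominates} $w$ iff $m:=\frac12\dv Y$ is
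a Radon measure on $\Omega$ and, almost everywhere,
\begin{equation}\label{e:dom}
Y\cdot\nabla w=0,\qquad |Y_2-Z_2|\le\lambda(Y_1-Z_1).
\end{equation}
A point $p\in\Omega$ is a \emph{lower birth} of $w$ iff $w(p')>w(p)$ for
all $p'\preceq p$, $p'\ne p$, close enough to $p$. It is an \emph{upper
birth} iff it is a lower birth of $-w$. Its \emph{level} is $w(p)$. For a
Borel set $A\subset\Omega$ we put
\[
\beta_w(A):=\int_\R dc\ \#\{\text{births of $w$ in $A$ with level $c$}\}.
\]
\end{definition}

The births of each kind form a Borel set. Hence the integrand is Lebesgue
measurable \cite[2.10.10]{Fe} and $\beta_w$ is a Borel measure. Note that
$Z$ does not change if $w$ is replaced by $-w$, and that $Z$ dominates
$w$ as soon as its divergence is a Radon measure. For a triangle
$\Delta$ let
\[
I_\Delta:=\big(\min_\Delta w,\ \min_{\Delta_0}w\big)\cup
\big(\max_{\Delta_0}w,\ \max_\Delta w\big).
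\]

\begin{lemma}\label{l:tri}
Let $Y$ dominate $w$. Then $m^+(\Delta\cap w^{-1}(C))\ge|C|$ for every
triangle $\Delta$ and every Borel set $C\subset I_\Delta$.
\end{lemma}

\begin{proof}
By symmetry we consider only the first interval, which we call $I$.
Passing to a smaller triangle with base in $\Delta_0$, we may assume that
$\min_\Delta w$ is attained at the apex $(t_1,x_1)$. Let
$0\le\phi\in C^1_{\rm c}(I)$ and $\Phi'=\phi$. Put
$\psi:=t_1-t-|x-x_1|/\Lambda$ and $s:=\sgn(x-x_1)$. Since $\phi(w)$
vanishes near $\Delta_0$, the function
$\id_\Delta\,\phi(w)\min\{\psi/\kappa,1\}$ is Lipschitz with compact
support. Testing $\dv Y=2m$ with it and using \eqref{e:dom}, we get
\[
2\int_\Delta\phi(w)\,dm^+\ge
\frac1\kappa\iint_{\Delta\cap\{\psi<\kappa\}}\!\!\phi(w)
\Big(Y_1+\frac s\Lambda Y_2\Big)
\ge\frac1\kappa\iint_{\Delta\cap\{\psi<\kappa\}}\!\!\phi(w)
\Big|w_x-\frac s\Lambda w_t\Big|.
\]
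The right-hand side is the average over $r\in(0,\kappa)$ of the total
variation of $\Phi(w)$ along the broken line $\Delta\cap\{\psi=r\}$. This
line starts and ends on $\Delta_0$, where $w$ lies above $\supp\phi$. For
small $\kappa$ it passes through a point where $w$ lies below
$\supp\phi$. The variation is thus at least $2\int\phi$. Hence
$\int_\Delta\phi(w)\,dm^+\ge\int\phi$, which is the claim.
\end{proof}

\begin{lemma}\label{l:birth}
Let $Y$ dominate $w$. Then $\beta_w\le m^+$, and $\beta_w$ is
concentrated on countably many graphs $\{x=\gamma(t)\}$ of
$\Lambda$-Lipschitz functions.
\end{lemma}

\begin{proof}
We discard the countably many levels $\min_\Delta w$ and $\max_\Delta w$,
with $\Delta$ rational. Let $p$ be a lower birth with level $c$. On the
base of a small triangle with apex $p$ we have $w>c$. Moving the apex
slightly forward in time, we find arbitrarily small rational triangles
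$\Delta$ containing $p$ in their interior, with $w>c$ on $\Delta_0$. Then
$c\in I_\Delta$. Upper births are treated in the same way.

For $A\Subset\Omega$ let $\mu_A$ be the density of the absolutely
continuous part of the image of $m^+|_A$ under $w$. Let $O\Subset\Omega$
be open. For a.e.\ $c$ the following two facts hold. By
Lemma~\ref{l:tri}, $\mu_\Delta(c)\ge1$ whenever $\Delta$ is rational and
$c\in I_\Delta$. Moreover $\sum_i\mu_{\Delta_i}(c)\le\mu_O(c)$ for every
finite family of disjoint rational triangles in $O$. Thus $O$ contains at
most $\mu_O(c)$ births with level $c$. Integrating, we obtain
$\beta_w(O)\le m^+(O)$, whence $\beta_w\le m^+$.

In particular, for a.e.\ $c$ the births with level $c$ are locally
finite. Let $p$ be a lower birth with such a level. Choose $\Delta$ as
above, containing no other birth with level $c$. Suppose that
$p'\in\Delta$ and $w(p')\le c$. An earliest point of the compact set
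$\{p''\in\Delta:p''\preceq p',\ w(p'')\le c\}$ does not lie on
$\Delta_0$, so it is a lower birth with level $c$. It therefore equals
$p$, and $p\preceq p'$. We have shown that $p$ belongs to
\[
S_\Delta:=\big\{p\in\Delta:\ p\preceq p'\text{ for all }p'\in\Delta
\text{ with }w(p')\le w(p)\big\}.
\]
Any two points of $S_\Delta$ are comparable for $\preceq$, so $S_\Delta$
is contained in a $\Lambda$-Lipschitz graph. The same argument applies to
$-w$.
\end{proof}

We turn to the converse estimate. For a polygonal arc $S$, let $N_S(c)$
be the number of sign changes of $w-c$ along $S$. This is the supremum of
the $N$ for which $w-c$ has strictly alternating signs at $N+1$ ordered
points of $S$. By Banach's indicatrix theorem, $\int dc\,N_S(c)$ is the
total variation of $w$ along $S$.

\begin{lemma}\label{l:sturm}
For every diamond $Q$ there is a function $n_Q\ge0$ with
$\int dc\,n_Q(c)\le\beta_w(Q)$ and the following property. If $S$ is
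either $\partial^+Q$ or a segment in $Q$ on which $t$ is constant, then
\begin{equation}\label{e:sturm}
N_S(c)\le N_{\partial^-Q}(c)+2n_Q(c)\qquad\text{for all }c\in\R.
\end{equation}
\end{lemma}

\begin{proof}
Let $n_Q(c)$ be the lower limit, as $j\to\infty$, of the number of lower
births in $Q$ with level $c-1/j$ plus the number of upper births in $Q$
with level $c+1/j$. The integral bound follows from Fatou's lemma.

Let $R:=Q$ if $S=\partial^+Q$. Otherwise let $R$ be the part of $Q$ which
is not later than $S$. The boundary of the convex polygon $R$ consists of
the arc $\partial^-R:=R\cap\partial^-Q$ and of a second arc containing
$S$. Call a connected component of $R\cap\{w\ne c\}$ \emph{inner} if it
does not meet $\partial^-R$. Let $C$ be an inner component on which
$w<c$, and let $c'\in(\inf_Cw,c)$. The set $C\cap\{w\le c'\}$ is compact
and disjoint from $\partial^-R$, so an earliest point of it is a lower
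birth with level $c'$. Arguing symmetrically where $w>c$, we see that
there are at most $n_Q(c)$ inner components.

Let now $z_0,\dots,z_N$ be ordered points of $S$ at which $w-c$
alternates in sign, and let $k$ be the number of inner components
containing some of them. We prove by induction on $k$ that
$N\le N_{\partial^-Q}(c)+2k$.

If $k=0$, join each $z_i$ to a point $z_i'\in\partial^-R$ by a path in
its component. Consecutive paths are disjoint, so the $z_i'$ are ordered
along $\partial^-R$. Hence $N\le N_{\partial^-Q}(c)$.

Let $k\ge1$; we may assume $N>2$. Among the $k$ components, choose $C$ so
as to minimize $j-i$, where $z_i$ and $z_j$ are the first and the last of
our points lying in $C$. Suppose that $j>i$. Then $z_{i+1}\notin C$, and
a path in $C$ from $z_i$ to $z_j$ separates $z_{i+1}$ from $\partial^-R$
and from the $z_l$ with $l<i$ or $l>j$. The component of $z_{i+1}$ is
then inner and contradicts minimality. So $C$ contains only $z_i$.
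Removing $z_i$ and one of its neighbours preserves alternation, lowers
$N$ by two, and lowers $k$ by at least one.
\end{proof}

\begin{proposition}\label{p:rep}
Let $Y$ dominate $w$. Then $\varrho:=\frac12\dv Z$ is a Radon measure,
and
\[
\varrho^+=\beta_w,\qquad \varrho^+\le m^+,\qquad \varrho^-\le m^-.
\]
In particular $\varrho^+$ is concentrated on countably many
$\Lambda$-Lipschitz graphs.
\end{proposition}

\begin{proof}
Let $Q$ be a small diamond centred at the origin. For a.e.\ $p$, the
divergence of the Lipschitz field $p\mapsto\iint_{p+Q}Z$ is the outward
flux of $Z$ through the boundary of $p+Q$. Since
$Z_1\pm Z_2/\Lambda=|w_x\mp w_t/\Lambda|$, this flux equals the total
variation of $w$ along $\partial^+(p+Q)$ minus that along
$\partial^-(p+Q)$. By \eqref{e:sturm} it is at most $2\beta_w(p+Q)$. We
divide by $|Q|$ and shrink $Q$. Together with Lemma~\ref{l:birth}, this
gives $\varrho\le\beta_w\le m^+$ in distributions.

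Hence $\varrho$ is a Radon measure and $Z$ dominates $w$.
Lemma~\ref{l:birth} with $Y=Z$ gives $\beta_w\le\varrho^+$, so that
$\varrho^+=\beta_w$. Finally, the reflection $(t,x)\mapsto(T-t,-x)$
preserves \eqref{e:time} and \eqref{e:dom} and changes the signs of
$\varrho$ and $m$. This proves $\varrho^-\le m^-$.
\end{proof}

\section{Shocks of solutions with finite cost}\label{s:4}

From now on $f$ and $D$ are extended to $\R$ as continuous functions,
constant on each side of $[0,1]$. By a \emph{viscosity solution} we mean
one of $b_t+f(b_x)=0$. We use two classical facts
\cite{CL}, \cite[Chapters II and III]{BC}. Viscosity solutions are stable
under locally uniform limits. Moreover, if $b^1,b^2$ are continuous on a
triangle $\Delta$ and are viscosity solutions in its interior, then
\begin{equation}\label{e:cone}
\max_\Delta\,(b^1-b^2)=\max_{\Delta_0}\,(b^1-b^2).
\end{equation}

We also use an elementary criterion. Let $\bar b$ be Lipschitz on an open
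set, with $0\le\bar b_x\le1$. Suppose that at each point $p_0=(t_0,x_0)$,
for all $v\in[0,1]$, both signs and all small $r$,
\begin{equation}\label{e:planes}
\pm(\bar b-P^v)(p_0)\le\max_{|x-x_0|\le5\Lambda r}
\pm(\bar b-P^v)(t_0-r,x).
\end{equation}
Then $\bar b$ is a viscosity solution. Indeed, let $\bar b-\varphi$ have
a local maximum at $p_0$, with $\varphi$ smooth. Then
$v:=\varphi_x(p_0)\in[0,1]$, and \eqref{e:planes} gives
$0\le-r[\varphi_t(p_0)+f(v)]+o(r)$. Local minima are treated likewise.

In the rest of this section $u$ is a fixed weak solution with
$H(u)<+\infty$, $b$ is its potential, and $w^v$ is as in \eqref{e:wv}.
Choose a countable dense set $V\subset[0,1]$ such that
$\|\varrho_u^+(v)\|<+\infty$ for $v\in V$. By Proposition~\ref{p:rep}
there are $\Lambda$-Lipschitz functions $\gamma_k:[0,T]\to\R$, $k\ge1$,
such that each $\varrho_u^+(v)$, $v\in V$, is concentrated on the union
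$\Gamma$ of their graphs.

A \emph{blow-up} of $b$ at $p_0$ is a locally uniform limit of
$p\mapsto[b(p_0+r_np)-b(p_0)]/r_n$, with $r_n\downarrow0$. We recall the
following density theorem \cite[Section~2.9]{AFP}. If a positive Radon
measure $\mu$ vanishes on a Borel set $A$, then
\begin{equation}\label{e:dens}
\mu(B_r(p))=o(r)\qquad\text{for $\mc H^1$-a.e.\ }p\in A.
\end{equation}

\begin{lemma}\label{l:blow}
Let $p_0\in\Omega$ and let $O\subset\R^2$ be open. Suppose that
$\varrho_u^+(v)(p_0+r\Delta)=o(r)$ for every $v\in V$ and every triangle
$\Delta\subset O$. Then every blow-up $\bar b$ of $b$ at $p_0$ is a
viscosity solution in $O$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:tri}, the set $I_{p_0+r\Delta}$ associated with $w^v$ has
measure $o(r)$. Hence $\bar b-P^v$ attains its maximum and its minimum
over $\Delta$ on $\Delta_0$. This extends by continuity from $v\in V$ to
$v\in[0,1]$, and it implies \eqref{e:planes}.
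\end{proof}

Let $\gamma$ be one of the $\gamma_k$. For a.e.\ $t$ we define, for all
$v\in[0,1]$,
\begin{equation}\label{e:g}
g_t(v):=\frac{d}{dt}w^v(t,\gamma(t))
=f(v)-\dot\gamma(t)\,v+\frac d{dt}b(t,\gamma(t)).
\end{equation}
Let $\underline u^\pm(t)\le\overline u^\pm(t)$ be the lower and upper
limits of $[b(t,\gamma(t)+y)-b(t,\gamma(t))]/y$ as $y\to0^\pm$. They are
Borel functions of $t$ with values in $[0,1]$.

\begin{lemma}\label{l:curve}
For a.e.\ $t$ the following statements hold.
\begin{itemize}
\item[(a)] As $(s,y)\to0$ with $\pm y\ge0$, up to errors $o(|s|+|y|)$,
\[
\underline u^\pm(t)|y|\le
\pm\big[b(t+s,\gamma(t+s)+y)-b(t+s,\gamma(t+s))\big]
\le\overline u^\pm(t)|y|.
\]
\item[(b)] The function $g_t$ vanishes on
$[\underline u^-(t),\overline u^-(t)]\cup
[\underline u^+(t),\overline u^+(t)]$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By the theorems of Lusin and Egorov, almost all of $(0,T)$ is covered
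by countably many compact sets on which the four Dini derivatives are
continuous and the limits defining them are uniform. Let $t$ be a density
point of one of these sets. If $t+s$ belongs to the set, the inequalities
are clear. In general $t+s$ is within $o(|s|)$ of the set, and we use
that $b$ and $\gamma$ are Lipschitz.

(b) It is enough to consider the right side of the curve. Let $v\in V$.
Apply Lemma~\ref{l:sturm} to $w^v$ in all rational diamonds. We find a
null set $C_v\subset\R$ such that, for $c\notin C_v$ and \emph{every}
$t\in(0,T)$, the function $w^v(t,\cdot)-c$ has locally finitely many sign
changes. Suppose that $\underline u^+(t)<v<\overline u^+(t)$. Then
$w^v(t,\cdot)-w^v(t,\gamma(t))$ changes sign infinitely often near
$\gamma(t)$, so $w^v(t,\gamma(t))\in C_v$. The derivative of a Lipschitz
function vanishes a.e.\ on the preimage of a null set, so $g_t(v)=0$ for
a.e.\ such $t$. Since $V$ is countable and dense, this proves the claim
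for a.e.\ $t$ with $\underline u^+(t)<\overline u^+(t)$.

Suppose now that $\underline u^+(t)=\overline u^+(t)=:u^+$. By (a), every
blow-up $\bar b$ at $(t,\gamma(t))$ is affine on the half-plane
$O:=\{(s,x):x>\dot\gamma(t)s\}$, and there
$\bar b_s+f(\bar b_x)=g_t(u^+)$. Apply \eqref{e:dens} to the restriction
of $\varrho_u^+(v)$, $v\in V$, to the complement of the graph of
$\gamma$. It shows that, for a.e.\ $t$, the hypothesis of
Lemma~\ref{l:blow} holds for $O$. Hence $g_t(u^+)=0$.
\end{proof}

Consider the open intervals
\[
J_+(t):=\big(\overline u^-(t),\underline u^+(t)\big),\qquad
J_-(t):=\big(\overline u^+(t),\underline u^-(t)\big),
\]
where an interval is empty if its endpoints are not in increasing order.
At most one of them is nonempty. They correspond to an upward and a
downward jump of $u$. We set
\begin{equation}\label{e:xi}
\xi(t,v):=[g_t(v)]^-\,\id_{J_+(t)}(v)+[g_t(v)]^+\,\id_{J_-(t)}(v).
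\end{equation}
By Lemma~\ref{l:curve}(b), $\xi(t,\cdot)$ is $2\Lambda$-Lipschitz, and it
vanishes at $0$ and $1$. Let $\xi_k$ be this function for
$\gamma=\gamma_k$. Let $A_k$ be a Borel set of full measure in
$\{t\in(0,T):\gamma_k(t)\ne\gamma_l(t)\text{ for }l<k\}$ on which
\eqref{e:g} and Lemma~\ref{l:curve} hold for $\gamma_k$.

\begin{lemma}\label{l:HG}
We have
\[
H_\Gamma:=\sum_k\int_{A_k}dt\int_0^1dv\,a(v)\,\xi_k(t,v)\le H(u).
\]
\end{lemma}

\begin{proof}
Fix $v$ with $\|\varrho_u^+(v)\|<+\infty$. Let $t\in A_k$ be such that
$\xi_k(t,v)>0$, say with $v\in J_+(t)$, so that $g_t(v)<0$. By
Lemma~\ref{l:curve}(a) there is $\kappa>0$ such that
\[
w^v(t+s,\gamma_k(t+s)+y)-w^v(t,\gamma_k(t))\ge
g_t(v)s+\kappa|y|-o(|s|+|y|).
\]
Hence $(t,\gamma_k(t))$ is a lower birth of $w^v$. If $v\in J_-(t)$, it
is an upper birth. The area formula for $t\mapsto w^v(t,\gamma_k(t))$ and
Proposition~\ref{p:rep} now give
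$\sum_k\int_{A_k}dt\,\xi_k(t,v)\le\beta_{w^v}(\Omega)=\|\varrho_u^+(v)\|$.
\end{proof}

\section{$\Gamma$-convergence of $H_\eps$}\label{s:5}

We use the following a priori information, taken from
\cite[Lemmas~3.1 and 3.2]{BBMN}. Let $H_\eps(u^\eps)$ be bounded. Then
$u^\eps$ solves \eqref{e:control} with a field $E^\eps$ such that
$H_\eps(u^\eps)=\frac1{2\eps}\iint\sigma(u^\eps)(E^\eps)^2$, and
$\eps(u^\eps_x)^2$ is bounded in $L_{1,\loc}([0,T]\times\R)$. Moreover,
for $\eta\in C^2([0,1])$, $q'=\eta'f'$ and
$\varphi\in C^\infty_{\rm c}([0,T)\times\R)$,
\begin{multline}\label{e:entropy}
-\int dx\,\eta(u^\eps(0))\varphi(0)
-\iint\big[\eta(u^\eps)\varphi_t+q(u^\eps)\varphi_x\big]\\
=\iint\Big[\sigma(u^\eps)E^\eps-\frac\eps2D(u^\eps)u^\eps_x\Big]
\big[\eta''(u^\eps)u^\eps_x\,\varphi+\eta'(u^\eps)\varphi_x\big].
\end{multline}

\smallskip\noindent
\textbf{Proof of Theorem~\ref{t:main}, item (i): $\Gamma$-liminf
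inequality.}
Passing to a subsequence, we may assume that $H_\eps(u^\eps)$ has a
finite limit and that $u^\eps$ generates a Young measure $\nu$, whose
barycentre is $u$. We may also assume that the images under $u^\eps$ of
the measures $\frac1{2\eps}\sigma(u^\eps)(E^\eps)^2\,dt\,dx$ converge
weakly to a measure $\pi$ on $[0,1]$. The mass of $\pi$ is
$\lim_\eps H_\eps(u^\eps)$. Set $Y^v:=\nu(Z^v)$ and
$m(v):=\frac12\dv Y^v$.

For $\varphi$ supported in a fixed compact subset of $\Omega$, the
right-hand side of \eqref{e:entropy} is the sum of two terms, bounded by
$C\|\varphi\|_\infty$ and by $C\sqrt\eps\,\|\varphi_x\|_{L_2}$. By
Murat's lemma, $\eta(u^\eps)_t+q(u^\eps)_x$ is precompact in
$H^{-1}_\loc(\Omega)$. We apply the div-curl lemma, following Tartar
\cite{Ta}, to the pairs $(z-v,f(z)-f(v))$ and $(\eta,q)$. We then
approximate $Z^v$ uniformly by pairs $(\eta,q)$. Since
$(z-v)Z^v_2(z)=[f(z)-f(v)]Z^v_1(z)$, we obtain, a.e.\ in $\Omega$ and for
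all $v$,
\begin{equation}\label{e:tartar}
(u-v)\,Y_2^v=[\nu(f)-f(v)]\,Y_1^v.
\end{equation}
The choice $v=u(t,x)$ shows that $\nu(f)=f(u)$. By \eqref{e:entropy} with
$\eta(z)=z$, it follows that $u$ is a weak solution. Then
\eqref{e:tartar} says that $Y^v\cdot\nabla w^v=0$. Where $u\ge v$ we have
\[
Y^v-Z^v(u)=2\int_{[0,v)}\nu(dz)\,\big(v-z,\ f(v)-f(z)\big),
\]
and a symmetric formula holds where $u\le v$. Thus $Y^v$ satisfies
\eqref{e:dom} for $w=w^v$.

Let now $\eta''\ge0$ and $\varphi\in C^\infty_{\rm c}(\Omega)$ with
$0\le\varphi\le1$. In \eqref{e:entropy} we use the inequality
$(\sigma E-\frac\eps2Du_x)u_x\le\sigma E^2/(2\eps a)$ and let $\eps\to0$.
In view of \eqref{e:kruz},
\[
\int dv\,\eta''(v)\,m(v)(\varphi)\le\int\pi(dv)\,\frac{\eta''(v)}{a(v)}.
\]
Hence, for a.e.\ $v$, $a(v)\,m(v)(\varphi)$ is at most the density at $v$
of the absolutely continuous part of $\pi$. Taking the supremum over a
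countable dense family of $\varphi$, we get
\begin{equation}\label{e:mbound}
\int dv\,a(v)\,\|m^+(v)\|\le\lim_\eps H_\eps(u^\eps).
\end{equation}
So $Y^v$ dominates $w^v$ for a.e.\ $v$, and Proposition~\ref{p:rep} gives
\begin{equation}\label{e:pm}
\varrho_u^\pm(v)\le m^\pm(v).
\end{equation}
The claim follows from \eqref{e:mbound} and \eqref{e:pm}.
\qed

\smallskip
The next result allows us to construct recovery sequences in the weak
topology only, even if $f$ has affine parts.

\begin{proposition}\label{p:strong}
Suppose that, along a sequence $\eps\to0$, we have $u^\eps\to u$ in
$\mc U$, $u^\eps(0)\to u(0)$ in $L_{1,\loc}(\R)$, and
$\varlimsup_\eps H_\eps(u^\eps)\le H(u)<+\infty$. Then $u^\eps\to u$ in
$\mc X$.
\end{proposition}

\begin{proof}
With the notation of the previous proof, we must show that
$\nu=\delta_u$. For $\varphi\in C^\infty_{\rm c}([0,T)\times\R)$ let
\[
\hat m(v)(\varphi):=-\frac12\iint Y^v\cdot\nabla\varphi
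-\frac12\int dx\,|u(0)-v|\,\varphi(0).
\]
Since the initial data converge strongly, the proof of \eqref{e:mbound}
applies to these test functions. It shows that, for a.e.\ $v$,
$\hat m(v)$ is a Radon measure on $[0,T)\times\R$, and that
$\int dv\,a(v)\|\hat m^+(v)\|\le H(u)$. The restriction of $\hat m(v)$ to
$\Omega$ is $m(v)$. Comparing with \eqref{e:pm}, we deduce that for
a.e.\ $v$ we have $m^+(v)=\varrho_u^+(v)$, and that $\hat m^+(v)$ does
not charge $\{t=0\}$. Since $m^-(v)\ge\varrho_u^-(v)$, it follows that
$m(v)\le\varrho_u(v)$.

Let $\varphi\ge0$. Let $\chi_\kappa(t)$ be smooth and nondecreasing,
equal to $0$ near $t=0$ and to $1$ for $t\ge\kappa$. Then
\begin{align*}
\hat m(v)(\varphi)&\le\lim_{\kappa\to0}m(v)(\chi_\kappa\varphi)
\le\varlimsup_{\kappa\to0}\varrho_u(v)(\chi_\kappa\varphi)\\
&\le-\frac12\iint Z^v(u)\cdot\nabla\varphi
-\frac12\int dx\,|u(0)-v|\,\varphi(0).
\end{align*}
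The last inequality holds because $u(t)\to u(0)$ weakly* and $|\cdot-v|$
is convex. Thus $\zeta:=Y^v-Z^v(u)$ satisfies
$\iint\zeta\cdot\nabla\varphi\ge0$, and this extends to Lipschitz
$\varphi\ge0$. Take $\varphi=(\bar t-t)^+(L-|x|-\Lambda t)^+$, with
$\bar t<T$ and $L>0$ arbitrary. Since $|\zeta_2|\le\lambda\zeta_1$, we
find $\zeta_1=0$. This means that $\nu(|\cdot-v|)=|u-v|$ for a.e.\ $v$,
that is, $\nu=\delta_u$.
\end{proof}

\noindent
\textbf{Proof of Theorem~\ref{t:main}, item (ii): $\Gamma$-limsup
inequality.}
We use the notation of Section~\ref{s:4} and fix $\delta\in(0,1)$. In
Step~1 we select finitely many pieces of shocks. In Step~2 we define a
control along them and bound its cost. In Steps~3--5 we show that the
controlled potential stays within $O(\delta)$ of $b$. In Step~6 we let
$\delta\to0$.

\smallskip\noindent\textit{Step 1. Selection of the shocks.}
Let $A_k^\delta:=\{t\in A_k:\max_v\xi_k(t,v)>\delta\}$. For
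$t\in A_k^\delta$ the Lipschitz bound on $\xi_k(t,\cdot)$ gives
$\int dv\,\xi_k(t,v)\ge\delta^2/(2\Lambda)$. Since $\inf a>0$,
Lemma~\ref{l:HG} implies $\sum_k|A_k^\delta|<+\infty$.

For each $t\in A_k^\delta$ we can choose a sign $\theta$, a continuous
function $h\ge0$ and a Lipschitz function $\tau\ge0$, both compactly
supported in $J_\theta(t)$, such that
\begin{equation}\label{e:label}
h\le\xi_k(t,\cdot)\le h+\delta,\qquad
\tau^2\le(1+\delta)\sigma,\qquad \tau^2\ge\sigma\ \text{ on }\supp h.
\end{equation}
The triple $(\theta,h,\tau)$ can be taken from a fixed countable family.
Indeed, take $h=(\tilde h-\delta/2)^+$, where $\tilde h$ belongs to a
countable dense subset of $C([0,1])$ and is within $\delta/4$ of
$\xi_k(t,\cdot)$. Then choose one $\tau$ for each $h$ and each compact
rational subinterval of $(0,1)$ containing $\supp h$ in its interior.

We split each $A_k^\delta$ into countably many Borel sets on which a
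single triple works. We keep finitely many of all these sets and replace
them by compact nowhere dense subsets. We thus obtain compact sets
$T_j\subset A^\delta_{k(j)}$ and triples $(\theta_j,h_j,\tau_j)$,
$j=1,\dots,n$, such that \eqref{e:label} holds for $t\in T_j$. The sets
\[
K_j:=\{(t,\gamma_{k(j)}(t)):t\in T_j\}
\]
are compact and pairwise disjoint. Let $K:=\bigcup_jK_j$. Since
$\sum_k|A_k^\delta|<+\infty$, the selection can be made so that
\[
T_*:=\big\{t:\ t\in A_k^\delta\text{ and }(t,\gamma_k(t))\notin K
\text{ for some }k\big\}
\]
has measure at most $\delta$.

\smallskip\noindent\textit{Step 2. The control and its cost.}
Given a continuous, compactly supported $h\ge0$, fix a solution $W_h$ of
\begin{equation}\label{e:profile}
\tfrac12D(W_h)\,W_h'=h(W_h)+\delta.
\end{equation}
It is an increasing $C^1$ diffeomorphism of $\R$. Define
$e_j:=(2h_j/\tau_j)\circ W_{h_j}$, where the quotient is zero outside
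$\supp h_j$. This function is continuous and compactly supported. Set
\[
F^\eps(t,x,v):=-\sum_{j=1}^n\theta_j\,\id_{T_j}(t)\,
e_j\Big(\theta_j\,\frac{x-\gamma_{k(j)}(t)}\eps\Big)\,\tau_j(v).
\]
The $j$-th term is supported within distance $O(\eps)$ of $K_j$. In
particular, for small $\eps$ the terms have disjoint supports.

Let $u_0\in U$ satisfy $|u_0-u(0)|\le\delta/2$. For the theorem we only
need $u_0=u(0)$. Let $u^\eps\in\mc U$, with
$u_x^\eps\in L_{2,\loc}([0,T]\times\R)$, be a weak solution to
\begin{equation}\label{e:ueps}
u^\eps_t+f(u^\eps)_x=\frac\eps2\big(D(u^\eps)u^\eps_x\big)_x
+\big(F^\eps(t,x,u^\eps)\big)_x,\qquad u^\eps(0)=u_0.
\end{equation}
Such a solution is obtained in the usual way. One smooths the
coefficients and the datum and solves classically \cite[Ch.~V]{LSU}. One
then passes to the limit using the local energy estimate and the
Aubin--Lions lemma. The values stay in $[0,1]$ by the maximum principle,
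because $F^\eps$ vanishes for $v$ near $0$ and $1$.

By \eqref{e:Heps}, \eqref{e:label} and \eqref{e:profile}, for small $\eps$,
\begin{equation}\label{e:costbound}
\begin{aligned}
H_\eps(u^\eps)&\le\frac1{2\eps}\iint
\frac{F^\eps(t,x,u^\eps)^2}{\sigma(u^\eps)}
\le\frac{1+\delta}2\sum_j|T_j|\int dy\,e_j(y)^2\\
&=(1+\delta)\sum_j|T_j|\int dv\,\frac{D}{\tau_j^2}\,
\frac{h_j^2}{h_j+\delta}\le(1+\delta)H_\Gamma,
\end{aligned}
\end{equation}
with the convention $0/0=0$.

Let $b^\eps$ be the function with $b^\eps_x=u^\eps$, $b^\eps(0,0)=b(0,0)$
and $\mc L_\eps b^\eps=0$, where
\[
\mc L_\eps\psi:=\psi_t+f(\psi_x)-\frac\eps2\,d(\psi_x)_x
-F^\eps(t,x,\psi_x),\qquad d'=D.
\]
The $b^\eps$ are $1$-Lipschitz in $x$. By the equation, their averages
against a smooth function of $x$ are Lipschitz in $t$, uniformly in
$\eps$. Hence $\{b^\eps\}$ is precompact for locally uniform convergence.
Let $\tilde b$ be a limit point as $\eps\to0$. Since $F^\eps\to0$ in
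$L_1$, we have $|\tilde b_t|\le\|f\|_\infty$.

\smallskip\noindent\textit{Step 3. Comparison with barriers.}
Let $p_0=(t_0,x_0)\in\Omega$, $0<r<t_0$ and
$R:=[t_0-r,t_0]\times[x_0-5\Lambda r,x_0+5\Lambda r]$. Let $\psi^\eps$ be
Lipschitz functions on $R$, with $\psi^\eps_{xx}\in L_\infty$, converging
uniformly to $\psi$. Suppose that for small $\eps$ we have
$\mc L_\eps\psi^\eps\ge0$ a.e.\ in $R$, and that $\psi^\eps_{xx}$ and
$F^\eps$ vanish on $R\cap\{|x-x_0|\ge3\Lambda r\}$. We claim that
\begin{equation}\label{e:barrier}
(\tilde b-\psi)(p_0)\le\max_{|x-x_0|\le5\Lambda r}
(\tilde b-\psi)(t_0-r,x).
\end{equation}

For $B>0$ let
$\chi:=B\big[\big(|x-x_0|+\Lambda(t-t_0+r)-4\Lambda r\big)^+\big]^2$. In
$R$ this function vanishes for $|x-x_0|\le3\Lambda r$, and it satisfies
$\chi_t=\Lambda|\chi_x|$ and $\chi_{xx}\le2B$. Therefore
\[
\bar\psi:=\psi^\eps+\chi+\eps B\|D\|_\infty(t-t_0+r)
+\max_{|x-x_0|\le5\Lambda r}(b^\eps-\psi^\eps)(t_0-r,x)
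\]
satisfies $\mc L_\eps\bar\psi\ge0$. On the lateral sides of $R$ we have
$\chi\ge B\Lambda^2r^2$. So, for $B$ large and independent of $\eps$, the
function $z:=(b^\eps-\bar\psi)^+$ vanishes on the parabolic boundary of
$R$. Multiply $\mc L_\eps b^\eps-\mc L_\eps\bar\psi\le0$ by $z$ and
integrate in $x$. Since $f$ and $F^\eps$ are Lipschitz in $v$,
\[
\frac12\frac d{dt}\int dx\,z^2+\frac\eps2\min D\int dx\,z_x^2
\le C\int dx\,|z_x|\,z.
\]
Gronwall's lemma gives $z=0$. Evaluating at $p_0$ and letting $\eps\to0$,
we obtain \eqref{e:barrier}. The analogous statement holds for barriers
from below.

If $p_0\notin K$ and $r$ is small, we can take $\psi^\eps=P^v$ as a
barrier on both sides. By \eqref{e:planes}, $\tilde b$ is a viscosity
solution in $\Omega\setminus K$.

\smallskip\noindent\textit{Step 4. A local estimate.}
We claim that for a.e.\ $t_0\notin T_*$, for \emph{every} $x_0\in\R$ and
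for both signs,
\begin{equation}\label{e:local}
\pm(\tilde b-b)(t_0,x_0)\le\max_{|x-x_0|\le5\Lambda r}
\pm(\tilde b-b)(t_0-r,x)+2\delta r+o(r)
\end{equation}
as $r\downarrow0$. We prove it for the sign $+$. The other case follows
from the symmetry $b\mapsto x-b$, $f(v)\mapsto-f(1-v)$, which replaces
$v$ by $1-v$ in $D,\sigma,h_j,\tau_j$ and changes the signs $\theta_j$.

Sets of zero $\mc H^1$ measure project onto null sets of times. By
\eqref{e:dens}, after discarding a null set of $t_0$ we may therefore
assume the following.
\begin{itemize}
\item[--] If $(t_0,x)\notin\Gamma$, then
$\varrho_u^+(v)(B_r(t_0,x))=o(r)$ for all $v\in V$.
\item[--] For each $k$, $t_0$ is a Lebesgue point of $\dot\gamma_k$ and
of $\frac d{dt}b(t,\gamma_k(t))$. Moreover $t_0\in A_k$, unless
$\gamma_k(t_0)=\gamma_l(t_0)$ for some $l<k$.
\item[--] $t_0$ is a density point of each $T_j$ containing it.
\end{itemize}

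Suppose first that $p_0=(t_0,x_0)\notin\Gamma$. By Lemma~\ref{l:blow},
every blow-up of $b$ at $p_0$ is a viscosity solution in $\R^2$. By
Step~3 the same is true for $\tilde b$, since $p_0\notin K$. Every
sequence $r\downarrow0$ has a subsequence along which both blow-ups
exist. Applying \eqref{e:cone} to them, we obtain \eqref{e:local}, even
without the term $2\delta r$.

Suppose now that $p_0\in\Gamma$. Let $k$ be the least index with
$x_0=\gamma_k(t_0)$, so that $t_0\in A_k$, and write $\gamma=\gamma_k$.
If $p_0\in K_j$, then $k(j)=k$. For $r$ small, and then $\eps$ small, the
only term of $F^\eps$ which can be nonzero in $R$ is the one with
$p_0\in K_j$, if there is such a $j$. If $p_0\in K_j$ and $\theta_j=+1$,
set $h:=h_j$ and $\Theta:=T_j$. Otherwise set $h:=0$ and
$\Theta:=(0,T)$. Define
\[
v_+:=\overline u^+(t_0),\qquad v_-:=\underline u^-(t_0)\wedge v_+,\qquad
W:=(W_h\vee v_-)\wedge v_+,
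\]
and write $y:=(x-\gamma(t))/\eps$. We claim that
\begin{equation}\label{e:two}
g_{t_0}+h\ge-\delta\ \text{ on }[v_-,v_+],\qquad
-F^\eps(t,x,W(y))\ge2h(W(y))\,\id_\Theta(t)\ \text{ in }R.
\end{equation}

If $v_-=v_+$, then $J_+(t_0)$ is empty, $h=0$ and $W\equiv v_+$. We have
$g_{t_0}(v_+)=0$ by Lemma~\ref{l:curve}(b). If $p_0\in K_j$, then
$\tau_j$ is supported in $J_-(t_0)$, so $\tau_j(v_+)=0$. This proves
\eqref{e:two} in this case.

If $v_-<v_+$, then $J_-(t_0)$ is empty. By Lemma~\ref{l:curve}(b),
$g_{t_0}$ vanishes on $[v_-,v_+]\setminus J_+(t_0)$. Hence
$g_{t_0}\ge-\xi_k(t_0,\cdot)$ on $[v_-,v_+]$. Moreover
$\xi_k(t_0,\cdot)\le h+\delta$. This follows from \eqref{e:label} if
$p_0\in K$, and from $t_0\notin T_*$ otherwise. The second inequality in
\eqref{e:two} is an equality where $W=W_h$, by the definition of $e_j$.
Elsewhere $h(W)=0$, because $\supp h\subset(v_-,v_+)$, and $F^\eps\le0$.
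So \eqref{e:two} holds in this case too.

We now define
\begin{align*}
\omega(t)&:=2\delta+\max_{[0,1]}|g_t-g_{t_0}|
+2\|h\|_\infty\big(1-\id_\Theta(t)\big),\\
\psi^\eps(t,x)&:=b(t,\gamma(t))+\eps\int_0^ydy'\,W(y')
+\int_{t_0-r}^tds\,\omega(s).
\end{align*}
By \eqref{e:g}, \eqref{e:profile} and \eqref{e:two}, a.e.\ in $R$,
\[
\mc L_\eps\psi^\eps\ge g_t(W)+\omega-h(W)-\delta+2h(W)\id_\Theta\ge0.
\]
Since $|\gamma(t)-x_0|\le\Lambda r$ in $R$, the other hypotheses of
Step~3 hold as well. The limit of $\psi^\eps$ is
\[
\psi(t,x)=b(t,\gamma(t))+v_+(x-\gamma(t))^+-v_-(x-\gamma(t))^-
+\int_{t_0-r}^tds\,\omega(s).
\]
By the choice of $t_0$ we have $\psi(p_0)=b(p_0)+2\delta r+o(r)$. By
Lemma~\ref{l:curve}(a) we have $b\le\psi+o(r)$ on the bottom side of $R$.
Thus \eqref{e:barrier} yields \eqref{e:local}.

\smallskip\noindent\textit{Step 5. The uniform estimate.}
For either sign let
\[
M(t):=\max_{x\in\R}\Big[\pm(\tilde b-b)(t,x)-\delta\sqrt{1+x^2}\Big].
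\]
We have $|\tilde b-b|(0,x)\le\delta|x|/2$ and
$|(\tilde b-b)_t|\le2\|f\|_\infty$. Hence the maximum is attained,
$M(0)\le0$, and $M$ is Lipschitz with constant $2\|f\|_\infty$. Applying
\eqref{e:local} at a maximum point gives
\[
M(t_0)\le M(t_0-r)+(2+5\Lambda)\delta r+o(r)
\]
for a.e.\ $t_0\notin T_*$. Thus $M'\le(2+5\Lambda)\delta$ a.e.\ outside
$T_*$. Since $|T_*|\le\delta$, we conclude that
\begin{equation}\label{e:unif}
|\tilde b-b|(t,x)\le C_0\,\delta\sqrt{1+x^2},\qquad
C_0:=1+(2+5\Lambda)T+2\|f\|_\infty.
\end{equation}

\smallskip\noindent\textit{Step 6. Conclusion.}
Take $u_0=u(0)$. The bound \eqref{e:unif} holds for every limit point of
$\{b^\eps\}$, and $C_0$ does not depend on $\delta$. By this bound and
\eqref{e:costbound}, we can let $\delta=\delta(\eps)\to0$ so slowly that
$b^\eps\to b$ locally uniformly and
$\varlimsup_\eps H_\eps(u^\eps)\le H_\Gamma$. Then $u^\eps\to u$ in
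$\mc U$. By item (i) and Lemma~\ref{l:HG},
\begin{equation}\label{e:final}
H(u)\le\varliminf_\eps H_\eps(u^\eps)\le
\varlimsup_\eps H_\eps(u^\eps)\le H_\Gamma\le H(u).
\end{equation}
Finally, $u^\eps\to u$ in $\mc X$ by Proposition~\ref{p:strong}.
\qed

\smallskip\noindent
\textbf{Proof of Corollary~\ref{c:shock}.}
Let $A_k'$ be the set of $t\in A_k$ for which one of the intervals
$J_\pm(t)$ is nonempty. Let $u_k^-(t)$ and $u_k^+(t)$ be its endpoints
which are, respectively, a left and a right Dini derivative. By
Lemma~\ref{l:curve}(b), $g_t$ vanishes at both. This gives the
Rankine--Hugoniot relation and
$g_t(v)=f(v)-f(u_k^-)-\dot\gamma_k\,(v-u_k^-)$. By \eqref{e:xi}, the
formula to be proved is $H(u)=H_\Gamma$, which is contained in
\eqref{e:final}.
\qed

\smallskip\noindent
\textbf{Proof of Corollary~\ref{c:dense}.}
We repeat the construction with $\delta=1/n$, $n\ge2$. Choose
$\kappa\in(0,\delta/2]$ such that all the $\tau_j$ are supported in
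$(\kappa,1-\kappa)$, and take $u_0:=(u(0)\vee\kappa)\wedge(1-\kappa)$.
By the maximum principle we can take $\kappa\le u^\eps\le1-\kappa$. Let
$\tilde b^n$ be a limit point of $\{b^\eps\}$, and set
$\tilde u^n:=\tilde b^n_x$. By Theorem~\ref{t:main}(i) and
\eqref{e:costbound}, $\tilde u^n$ is a weak solution with
$H(\tilde u^n)\le(1+1/n)H(u)$. Its potential is $\tilde b^n$, because
$\nu(f)=f(\tilde u^n)$ in the proof of item (i).

By Step~3 and \eqref{e:cone}, the sets $I_\Delta$ associated with
$\tilde b^n-P^v$ are empty for all triangles disjoint from $K$. As in the
proof of Lemma~\ref{l:birth}, the births outside $K$ then have only
countably many levels. By Proposition~\ref{p:rep},
$\varrho^+_{\tilde u^n}(v)$ is supported in $K$ for a.e.\ $v$. The set
$\bigcup_jT_j$ is nowhere dense, so $\tilde u^n\in\mc S_\sigma$ with
$E^+=K$ and $E^-=[0,T]\times\R$.

By \eqref{e:unif}, $\tilde u^n\to u$ in $\mc U$. The $L_1$ norm is weakly
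lower semicontinuous, so we can choose $\eps_n\to0$ such that the
corresponding solutions $u^n$ of \eqref{e:ueps} satisfy
\eqref{e:costbound}, converge to $u$ in $\mc U$, and satisfy
\[
\|\tilde u^n-u\|_{L_1([0,T]\times[-L,L])}\le
\|u^n-u\|_{L_1([0,T]\times[-L,L])}+1/n,\qquad L=1,\dots,n.
\]
By Proposition~\ref{p:strong}, $u^n\to u$ in $\mc X$, and hence
$\tilde u^n\to u$ in $\mc X$. Being a $\Gamma$-limit, $H$ is lower
semicontinuous, so $H(\tilde u^n)\to H(u)$.
\qed

\appendix
\section{Hamilton--Jacobi equations}\label{s:A}

Let $\mc Y$ be the space of $b\in C([0,T];L_{2,\loc}(\R))$ with
$b_x\in\mc X$, taken modulo constants. Convergence in $\mc Y$ means
convergence of $b$ in $C([0,T];L_{2,\loc}(\R))$, up to constants, and of
$b_x$ in $\mc X$. The rescaled cost considered in
\cite[Appendix~B]{BBMN} is
\[
\mc K_\eps(b):=\frac1{2\eps}\iint\frac1{\sigma(b_x)}
\Big[b_t+f(b_x)-\frac\eps2D(b_x)b_{xx}\Big]^2
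\]
if $b_t,b_{xx}\in L_{2,\loc}([0,T]\times\R)$, and $+\infty$ otherwise.

\begin{theorem}
The functionals $\mc K_\eps$ $\Gamma$-converge on $\mc Y$. The limit
equals $H(b_x)$ if $b_t+f(b_x)=0$ weakly, and $+\infty$ otherwise.
\end{theorem}

\begin{proof}
The $\Gamma$-liminf inequality is \cite[Theorem~B.2(i)]{BBMN}. The
functions $b^\eps$ of Step~6 converge to $b$ in $\mc Y$. Moreover
$\mc K_\eps(b^\eps)$ is the first integral in \eqref{e:costbound}, so
$\varlimsup_\eps\mc K_\eps(b^\eps)\le H(b_x)$.
\end{proof}

\end{document}
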